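\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{rmks}[theorem]{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\title[Structural stability and density in higher rank]{Kleinian counterexamples to structural stability and density in higher rank}
\author{Claude}
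\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
We prove that Sullivan's structural stability theorem and the density theorem both fail in every complex simple Lie group $G$ of rank at least $2$, already for Kleinian groups. The fundamental group of a closed orientable fibered hyperbolic $3$-manifold has an open set of non-locally rigid quasi-isometric embeddings in $G$, none of which is Anosov. This also holds in all real simple Lie groups of higher rank, with four possible exceptions up to isogeny. Non-abelian free groups and closed hyperbolic surface groups have quasi-isometric embeddings in $G$ which are not limits of Anosov representations. Using free products, we obtain Zariski dense examples of the first kind in $\SL_d(\R)$, $d\geq 6$, and of the second kind in $\SL_d(\C)$, $d\geq 3$.
\end{abstract}

\maketitle

\section{Introduction}

Anosov representations, defined by Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}, play in a semisimple Lie group the role that convex cocompact representations play in $\mathsf{PSL}_2(\C)$. A basic problem is to locate them inside the set of all discrete faithful representations.

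Let $\Gamma$ be a non-elementary torsion-free hyperbolic group and $G$ a semisimple Lie group. A {\em robust quasi-isometric embedding} is an interior point of the set of quasi-isometric embeddings in $\Hom(\Gamma,G)$. A representation is {\em locally rigid} if it is an interior point of its conjugacy class. For $G=\mathsf{PSL}_2(\C)$ the problem is solved by two theorems. By Sullivan's structural stability theorem \cite{Sul}, a non-locally rigid representation with a neighbourhood of faithful representations is convex cocompact. By the density theorem \cite{BB,BCM,NS,Ohs}, every discrete faithful representation is a limit of convex cocompact ones. The first part of the next question goes back to Bochi--Potrie--Sambarino \cite[\S 4.4]{BPS}, Potrie \cite[Q.5]{Pot} and Kassel \cite[\S 8]{Kas}.

\begin{question}\label{question} Let $G$ be a simple Lie group of real rank at least $2$.

\noindent \textup{(i)} Is every non-locally rigid robust quasi-isometric embedding $\Gamma\to G$ Anosov?

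\noindent \textup{(ii)} Is every discrete faithful representation $\Gamma\to G$ a limit of Anosov representations?
\end{question}

Tsouvalas \cite{Tso24} answered both parts negatively in $\SL_d(\C)$ for $d\geq 30$, and in $\SL_d(\R)$ for $d$ at least several hundred. His groups are free products of lattices in $\mathsf{Sp}(n,1)$, and the proof rests on superrigidity. The known counterexamples to (i) in low dimension depend on torsion: they are a Coxeter group in $\SL_5^{\pm}(\R)$ \cite{DGKLM} and virtually free groups in $\GL_d(\R)$ and $\GL_d(\C)$, $d\geq 3$ \cite{Tso26}. Counterexamples to (ii) are known for surface groups in $\SL_4(\R)$ and $\SL_6(\R)$ \cite{Tso20}, and for free groups \cite{CLP} and surface groups \cite{BCP} in $\SL_3(\R)$. In each of these the obstruction is an element with a non-real eigenvalue, or with an eigenvalue of the wrong sign. Such obstructions disappear over $\C$, and to our knowledge (ii) was open for free and surface groups in every complex simple group of higher rank.

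We show that $\mathsf{PSL}_2(\C)$ is, up to isogeny, the only complex simple Lie group in which either theorem holds, and that Kleinian groups already provide counterexamples. All simple Lie groups below are connected and linear.

\begin{theorem}\label{stability} Let $G$ be a real or complex simple Lie group of real rank at least $2$ whose Lie algebra is not $\mathfrak{sl}_3(\R)$, $\mathfrak{sl}_4(\R)$, $\mathfrak{sp}_4(\R)$ or the split real form of $\mathfrak{g}_2$. Let $M$ be a closed orientable hyperbolic $3$-manifold which fibers over the circle. There is a non-empty open set $\Omega\subset\Hom(\pi_1M,G)$ such that:

\noindent \textup{(i)} $\Omega$ consists of quasi-isometric embeddings;

\noindent \textup{(ii)} no representation in $\Omega$ is Anosov;

\noindent \textup{(iii)} no representation in $\Omega$ is locally rigid.
\end{theorem}

This covers $\SL_d(\C)$ for $d\geq 3$ and $\SL_d(\R)$ for $d\geq 5$. By Agol's theorem \cite{Ago13}, it applies to a finite cover of every closed hyperbolic $3$-manifold. In large dimension it extends, virtually, to all non-elementary cubulated hyperbolic groups with vanishing first $\ell^2$-Betti number (Corollary \ref{cubulated}). Our second result disproves the higher rank form of Bers' density conjecture for surface groups.

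\begin{theorem}\label{density} Let $G$ be a complex simple Lie group of rank at least $2$. Let $\Gamma$ be a non-abelian free group of finite rank, a closed hyperbolic surface group, or any other torsion-free convex cocompact Kleinian group with $b_1(\Gamma)\geq 2$. There is a quasi-isometric embedding $\Gamma\to G$ which is not a limit of Anosov representations of $\Gamma$ in $G$.
\end{theorem}

In $\SL_3(\C)$ we also determine exactly which twists of a Fuchsian representation by a positive character are limits of Anosov representations (Corollary \ref{sharp}). The examples in Theorems \ref{stability} and \ref{density} lie in Levi subgroups, but both phenomena also occur for Zariski dense groups.

\begin{theorem}\label{zariski} \textup{(i)} For all $d\geq 3$ and $n\geq 3$, the free group of rank $n$ has a Zariski dense quasi-isometric embedding in $\SL_d(\C)$ which is not a limit of Anosov representations.

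\noindent \textup{(ii)} Let $d\geq 6$ and let $M$ be as in Theorem \ref{stability}. There is a non-empty open set of Zariski dense representations $\pi_1M\ast\Z\to\SL_d(\R)$ with properties \textup{(i)--(iii)} of Theorem \ref{stability}.
\end{theorem}

The basic examples are obtained by multiplying an Anosov representation into a Levi subgroup by a character into its centre. Such representations were studied by Barbot \cite{Bar} and Lahn \cite{Lah}, and they appear in \cite{CLP,BCP}. Lahn showed that they are quasi-isometric embeddings, including for $3$-manifold groups in $\SL_3(\C)$, and determined when they are Anosov. Our contribution is the control of {\em all} their small deformations, by two separate arguments. If the character is large and has finitely generated kernel, the relations of the group confine every deformation to a conjugate of the Levi subgroup (Theorem \ref{fibration}). Free and surface groups have no such character. For them we give a recursion which produces, in any small deformation, an infinite sequence of elements with bounded singular value gap (Theorem \ref{criterion}). It is a covering argument in the spirit of the constructions of robustly vanishing Lyapunov exponents in \cite{BBD}.

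We do not settle Question \ref{question} (i) for free or surface groups in $\SL_d(\R)$ or $\SL_d(\C)$; see \cite[Prob. 1]{CLP}. The examples in Theorems \ref{density} and \ref{zariski} (i) are not claimed to be robust quasi-isometric embeddings.

\section{Background}

Let $\K=\R$ or $\C$. The singular values of $g\in\GL_d(\K)$ are $\|g\|=\sigma_1(g)\geq\cdots\geq\sigma_d(g)$. For a vector $p$ and a linear form $\theta$, we write $p\otimes\theta$ for the map $v\mapsto\theta(v)p$. The following observation will be used several times.

\begin{lemma}\label{kronecker} Let $z,w\in\C^*$ with $|w|<1<|z|$. Every $y$ in the closure of the group $\langle z,w\rangle$ in $\C^*$ is a limit of numbers $z^{m}w^{n}$ with $m,n\to+\infty$.
\end{lemma}

\begin{proof} In the compact group $\C^*/\langle z\rangle$, every element of the closure of $\langle w\rangle$ is a limit of powers $w^{n_j}$ with $n_j\to+\infty$. Hence $z^{m_j}w^{n_j}\to y$ for some integers $m_j$. Comparing moduli gives $m_j\to+\infty$.
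\end{proof}

\subsection{Quasi-isometric embeddings and Anosov representations}
Let $\Gamma$ be a finitely generated group with word length $|\cdot|$. Let $G$ be a simple Lie group with Cartan subspace $\mathfrak{a}$ and Cartan projection $\kappa:G\to\mathfrak{a}^+$. We use the characterization of Anosov representations from \cite{KLP,BPS}.

\begin{definition}\label{def} A representation $\rho:\Gamma\to G$ is a {\em quasi-isometric embedding} if $\|\kappa(\rho(\gamma))\|\geq c|\gamma|-C$ for some $c,C>0$ and all $\gamma$. Given a simple restricted root $\alpha$, it is {\em $\alpha$-Anosov} if $\alpha(\kappa(\rho(\gamma)))$ satisfies such a bound. It is {\em Anosov} if it is $\alpha$-Anosov for some $\alpha$.

For representations into $\GL_d(\K)$, quasi-isometric embeddings are defined using $\log(\sigma_1/\sigma_d)$, and {\em $k$-Anosov} representations using $\log(\sigma_k/\sigma_{k+1})$.
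\end{definition}

The conditions $k$-Anosov and $(d-k)$-Anosov are equivalent, and they pass to free factors. We need three further standard facts \cite{Lab,GW,GGKW}.

\smallskip
\noindent (A1) Anosov representations are quasi-isometric embeddings and form an open set.

\noindent (A2) For each $\alpha$ there is a non-trivial irreducible representation $\tau_\alpha:G\to\SL(V_\alpha)$ such that $\rho$ is $\alpha$-Anosov if and only if $\tau_\alpha\circ\rho$ is $1$-Anosov. For $G$ complex and simply connected, one can take the holomorphic representation whose highest weight is the fundamental weight $\omega_\alpha$.

\noindent (A3) A $1$-Anosov representation $\rho:\Gamma\to\GL(V)$ of a hyperbolic group has a continuous equivariant map $\xi:\partial_\infty\Gamma\to\mathbb{P}(V)$. If $\gamma$ has infinite order, then $\rho(\gamma)$ has a unique eigenvalue of maximal modulus. This eigenvalue is simple, and its eigenline, the {\em attracting line}, lies in the image of $\xi$.

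\begin{lemma}\label{summand} Let $\Gamma$ be a non-elementary hyperbolic group, and let $\rho:\Gamma\to\GL(V)$ be $1$-Anosov and preserve each summand of $V=\bigoplus_jV_j$. Then the attracting lines of all infinite order elements lie in the same $V_j$.
\end{lemma}

\begin{proof} The attracting line of one such element lies in some $V_j$. Then $\xi^{-1}(\mathbb{P}(V_j))$ is closed, invariant and non-empty. By minimality of the boundary action it equals $\partial_\infty\Gamma$.
\end{proof}

Torsion-free Kleinian groups lift to $\SL_2(\C)$ \cite{Cul}. By a {\em convex cocompact} subgroup of $\SL_2(\K)$ we mean a finitely generated, non-elementary, torsion-free subgroup $\Gamma$ whose inclusion is a quasi-isometric embedding. Each $\gamma\neq1$ in $\Gamma$ has an eigenvalue $\lambda(\gamma)$ of modulus greater than $1$, and attracting and repelling lines $\gamma^\pm$. We have $\lambda(\gamma)^{-n}\gamma^n\to Q_\gamma$, where $Q_\gamma$ is the projection onto $\gamma^+$ along $\gamma^-$. Two non-trivial elements with a common fixed line lie in a common cyclic subgroup.

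Our Zariski dense examples use the following form of Tits' ping-pong argument \cite{Tit}. Similar forms are used in \cite{Tso24,CLP}.

\begin{lemma}\label{pingpong} Let $\Delta$ be a non-trivial finitely generated group and $c>0$. Let $p\in\K^d$ and $\theta\in(\K^d)^*$ be non-zero, with $\theta(p)=0$. There is an open set $\mathcal{B}\subset\SL_d(\K)$, containing a matrix with $d$ distinct positive eigenvalues, with the following property. If $b\in\mathcal{B}$ and $\psi:\Delta\to\SL_d(\K)$ satisfies
\begin{equation}\label{pp}
|\theta(\psi(\gamma)p)|\geq c\|\psi(\gamma)\|,\qquad \|\psi(\gamma)\|\geq ce^{c|\gamma|}\qquad\forall\gamma\neq1,
\end{equation}
then the representation of $\Delta\ast\Z$ defined by $\psi$ and $b$ is a quasi-isometric embedding.
\end{lemma}

\begin{proof} After changing the basis and decreasing $c$, we may assume $p=e_1$, $\theta=e_d^*$ and $c\leq1$. Put $\varepsilon=c^2/16$. Choose $b$ with distinct positive eigenvalues whose top and bottom spectral projections $P^\pm$ have non-zero $(1,d)$-entries $q^\pm$. Conjugation by $\diag(T,1,\ldots,1,T^{-1})$ multiplies these entries by $T^2$, and all other entries by at most $T$. For large $T$ we get
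$$|q^\pm|>1,\qquad\|P^\pm/q^\pm-p\otimes\theta\|<\varepsilon.$$
After replacing $b$ by a power, we also have $b^{\pm1}=\lambda^\pm(P^\pm+R^\pm)$, where $P^\pm R^\pm=R^\pm P^\pm=0$, $\|R^\pm\|<\varepsilon$ and $|\lambda^\pm|>4c^{-2}$. These conditions persist on an open set $\mathcal{B}$. For $b\in\mathcal{B}$ and $n\neq0$ they give
$$b^n=t_n(p\otimes\theta+E_n),\qquad\|E_n\|\leq c^2/8,\qquad|t_n|\geq(4c^{-2})^{|n|}.$$

Let $\mathcal{C}=\{v\neq0:|\theta(v)|\geq\frac c2\|v\|\}$. For $v\in\mathcal{C}$ we have $b^nv=t_n\theta(v)(p+e)$ with $\|e\|\leq c/4$. For $\gamma\neq1$, the vector $w=\psi(\gamma)(p+e)$ satisfies $|\theta(w)|\geq\frac{3c}4\|\psi(\gamma)\|$ and $\|w\|\leq\frac54\|\psi(\gamma)\|$. Hence
$$\psi(\gamma)b^nv\in\mathcal{C},\qquad|\theta(\psi(\gamma)b^nv)|\geq e^{c(|\gamma|+|n|)}|\theta(v)|.$$
Starting from $v=e_d$, we see that a product $\psi(\gamma_1)b^{n_1}\cdots\psi(\gamma_k)b^{n_k}$ with all $\gamma_i\neq1$ and $n_i\neq0$ has norm at least $e^{c\sum(|\gamma_i|+|n_i|)}$. Every non-trivial element of $\Delta\ast\Z$ takes this form after adding at most one generator at each end.
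\end{proof}

\section{Twisting along a fibration}

Let $G$ be a simple Lie group, let $Z\in\mathfrak{a}$ be non-zero, and let $L$ be the centralizer of $Z$ in $G$. In every linear representation of $G$, the element $Z$ is diagonalizable with real eigenvalues, and $L$ preserves its eigenspaces. The following theorem is the source of all our robust examples.

\begin{theorem}\label{fibration} Let $\Gamma$ be a non-elementary hyperbolic group and $\varphi:\Gamma\to\Z$ an epimorphism with finitely generated kernel. Let $\rho_0:\Gamma\to L$ be a representation. Suppose that, in some linear representation of $G$, the action of $\rho_0$ on some eigenspace $W$ of $Z$ is Anosov. Set
$$\rho_s(\gamma):=\rho_0(\gamma)\exp(s\varphi(\gamma)Z).$$
For every sufficiently large $s$, there is an open neighbourhood $\Omega$ of $\rho_s$ in $\Hom(\Gamma,G)$ such that:

\noindent \textup{(i)} every $\rho\in\Omega$ is conjugated into $L$ by an element which tends to $1$ as $\rho\to\rho_s$;

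\noindent \textup{(ii)} every $\rho\in\Omega$ is a quasi-isometric embedding, is not Anosov, and is not locally rigid.
\end{theorem}

Part (i) is a stability statement for a fixed point in $G/L$, of the kind studied cohomologically by Stowe \cite{Sto}. We prove it directly.

\begin{proof} Fix $t\in\Gamma$ with $\varphi(t)=1$, and generators $x_1,\ldots,x_n$ of $\ker\varphi$. There are words $w_i^\pm$ with
\begin{equation}\label{relations} t^{\pm1}x_it^{\mp1}=w_i^\pm(x_1,\ldots,x_n).\end{equation}

\noindent {\em Step 1: An estimate independent of $s$.} Write $\mathfrak{g}=\mathfrak{l}\oplus\mathfrak{m}$, where $\mathfrak{l}=\ker\operatorname{ad}Z$ and $\mathfrak{m}$ is the sum of the other eigenspaces of $\operatorname{ad}Z$. Fix an inner product making the eigenspaces orthogonal. Choose $\varepsilon>0$ such that $u\mapsto\exp(u)L$ is a diffeomorphism from the $\varepsilon$-ball of $\mathfrak{m}$ onto an open subset of $G/L$. On a neighbourhood of $L$ in $G$, the conditions $g\in\exp(u(g))L$ and $\|u(g)\|<\varepsilon$ define a smooth function $u$ with values in $\mathfrak{m}$. It vanishes exactly on $L$, and
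\begin{equation}\label{equivariance}
u(lgl^{-1})=\Ad(l)u(g)\qquad\text{if } l\in L\text{ and }\|\Ad(l)u(g)\|<\varepsilon.
\end{equation}

Near the tuple $(\rho_0(x_j))_j\in L^n$, use the coordinates $g_j=\exp(u_j)l_j$. The smooth functions $u(w_i^\pm(g_1,\ldots,g_n))$ vanish when all $u_j$ vanish. Hence there is $C\geq1$ such that, on a neighbourhood of this tuple,
\begin{equation}\label{lipschitz}
\|u(w_i^\pm(g_1,\ldots,g_n))\|\leq C\max_j\|u(g_j)\|.
\end{equation}
Since $\rho_s(x_j)=\rho_0(x_j)$, the same constant $C$ works near $\rho_s$ for every $s$.

\medskip
\noindent {\em Step 2: Deformations stay in $L$.} On the $\nu$-eigenspace of $\operatorname{ad}Z$ we have $\Ad\rho_s(t)=e^{s\nu}\Ad\rho_0(t)$. Thus, for $s$ large, the element $l=\rho_s(t)$ satisfies
\begin{equation}\label{expansion}
\max\big\{\|\Ad(l)u\|,\|\Ad(l^{-1})u\|\big\}>2C\|u\|\qquad\forall u\in\mathfrak{m}\smallsetminus\{0\}.
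\end{equation}
Fix such an $s$. The inequality persists for $l\in L$ near $\rho_s(t)$. It also shows that $\Ad\rho_s(t)-1$ is invertible on $\mathfrak{m}$. So the map $\mathfrak{m}\times L\to G$, $(v,l)\mapsto\exp(v)l\exp(-v)$, is a local diffeomorphism at $(0,\rho_s(t))$.

Let $\rho$ be close to $\rho_s$. After conjugating by an element close to $1$, we may therefore assume $\rho(t)\in L$. Choose $i$ for which $u:=u(\rho(x_i))$ has maximal norm. If $\rho$ is close enough to $\rho_s$, then $\|\Ad\rho(t)^{\pm1}u\|<\varepsilon$, and (\ref{relations}), (\ref{equivariance}) and (\ref{lipschitz}) give
$$\|\Ad\rho(t)^{\pm1}u\|=\big\|u\big(w_i^\pm(\rho(x_1),\ldots,\rho(x_n))\big)\big\|\leq C\|u\|$$
for both signs. By (\ref{expansion}), $u=0$. Hence $\rho(\Gamma)\subset L$, which proves (i).

\medskip
\noindent {\em Step 3: Completing the proof.} By (i), it suffices to prove (ii) for $\rho:\Gamma\to L$ close to $\rho_s$. On $W$, the representations $\rho_s$ and $\rho_0$ differ by scalars, so $\rho_s|_W$ is Anosov. By (A1), $\rho|_W$ is a quasi-isometric embedding. Therefore so is $\rho$.

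Fix a simple root $\alpha$. As $\mathfrak{g}$ is simple, $Z$ acts on $V_\alpha$ by a non-zero traceless operator. Let $\nu^+>0>\nu^-$ be its extreme eigenvalues, with eigenspaces $V^\pm$. For $s$ large, the spectral radius of $\tau_\alpha\rho_s(t)$ is strictly larger on $V^+$ than on every other eigenspace of $Z$. The same holds for $\tau_\alpha\rho_s(t^{-1})$ and $V^-$. Both properties persist for $\rho$. If $\tau_\alpha\rho$ were $1$-Anosov, the attracting lines of $t$ and $t^{-1}$ would lie in different summands, contradicting Lemma \ref{summand}. There are finitely many $\alpha$, so by (A2) we can choose $s$ and $\Omega$ such that $\rho$ is not Anosov.

Finally, the representations $\gamma\mapsto\rho(\gamma)\exp(r\varphi(\gamma)Z)$ tend to $\rho$ as $r\to0^+$. They are not conjugate to $\rho$, because the spectral radius of $t$ on $V_\alpha$ is multiplied by $e^{r\nu^+}$.
\end{proof}

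\section{An open obstruction to the Anosov property}

The next theorem replaces the eigenvalue obstructions that are available over $\R$.

\begin{theorem}\label{criterion} Let $\Gamma$ be a finitely generated group, $V$ a complex vector space of dimension at least $3$, and $\rho:\Gamma\to\SL(V)$ a representation. Let $P_1,P_2\in\End(V)$ be projections of rank one with $P_1P_2=P_2P_1=0$. Suppose that, for every $x\in\R^*$, the operator
$$D_x:=xP_1+P_2$$
is a limit of scalar multiples of elements of $\rho(\Gamma)$. Then $\rho$ has a neighbourhood in $\Hom(\Gamma,\SL(V))$ containing no $1$-Anosov representation.
\end{theorem}

\begin{proof} Let $\Pi=D_1$, a projection onto a plane $E$. For $Y\in\End(V)$, the operator $D_xY\Pi$ vanishes on $\ker\Pi$ and takes values in $E$. Choose a closed ball $\mathcal{K}\subset\End(V)$ centred at $\Pi$, small enough that its elements have rank at least $2$ and that the following holds. For $Y\in\mathcal{K}$ and $x\in[-2,-\frac12]$, the eigenvalues $z_1,z_2$ of $D_xY\Pi$ on $E$ satisfy
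$$|z_1-x|<\tfrac1{10},\qquad|z_2-1|<\tfrac1{10}.$$
In particular, they are distinct and depend continuously on $x$.

\begin{claim}\label{recursion} There is a neighbourhood $\Omega$ of $\rho$ with the following property. For all $\rho'\in\Omega$ and $Y\in\mathcal{K}$, there are $g,h\in\Gamma$, an integer $N\geq1$ and $\zeta\in\C$ with $|\zeta|\geq2$, such that
$$\big(\zeta^{-1}\rho'(g)\,Y\rho'(h)\big)^N\in\mathcal{K}.$$
\end{claim}

\begin{proof}[Proof of Claim \ref{recursion}] Fix $Y\in\mathcal{K}$. We have $|z_1|>|z_2|$ at $x=-2$ and $|z_1|<|z_2|$ at $x=-\frac12$. Choose $x$ in between with $|z_1|=|z_2|$. On $E$, the operator $z_2^{-1}D_xY\Pi$ is diagonalizable with eigenvalues of modulus one. Its positive powers therefore accumulate at $\Pi$, and its $N$-th power lies in the interior of $\mathcal{K}$ for some $N\geq1$.

Approximate $D_x$ by $\zeta_1^{-1}\rho(g)$ and $\Pi$ by $\zeta_2^{-1}\rho(h)$. The operators $D_x$ and $\Pi$ are singular and $\det\rho=1$, so $|\zeta_1|,|\zeta_2|\to\infty$ as the approximations improve. Put $\zeta=z_2\zeta_1\zeta_2$. For good enough approximations, $|\zeta|\geq2$ and $(\zeta^{-1}\rho(g)Y\rho(h))^N$ lies in the interior of $\mathcal{K}$. With $g,h,N,\zeta$ fixed, this condition is open in the pair $(\rho,Y)$. The claim follows from the compactness of $\mathcal{K}$.
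\end{proof}

For the same reason, there are $\gamma_0\in\Gamma$ and $c_0\in\C$ with $|c_0|\geq1$ such that $c_0^{-1}\rho(\gamma_0)$ is interior to $\mathcal{K}$. Shrink $\Omega$ so that this holds for all $\rho'\in\Omega$, and fix $\rho'\in\Omega$. Suppose that $\rho'(\gamma_n)=c_nY_n$ with $Y_n\in\mathcal{K}$ and $|c_n|\geq2^n$. Apply the claim to $Y_n$ and set
$$\gamma_{n+1}:=(g\gamma_nh)^N,\qquad c_{n+1}:=(\zeta c_n)^N.$$
Then $c_{n+1}^{-1}\rho'(\gamma_{n+1})\in\mathcal{K}$ and $|c_{n+1}|\geq2^{n+1}$. It follows that $\|\rho'(\gamma_n)\|\to\infty$, so $|\gamma_n|\to\infty$. On the other hand, $\sigma_1/\sigma_2$ is bounded on $\mathcal{K}$, and hence along the sequence $\rho'(\gamma_n)$. Thus $\rho'$ is not $1$-Anosov.
\end{proof}

We first apply the theorem to twists of Fuchsian groups.

\begin{lemma}\label{line} Let $\Gamma<\SL_2(\R)$ be convex cocompact, and let $\varphi:\Gamma\to\R$ be a homomorphism with $\varphi(b)>\log|\lambda(b)|$ for some $b\neq1$. There is a projection $Q$ of rank one such that the closure $\mathcal{S}$ of $\{e^{-\varphi(\gamma)}\gamma:\gamma\in\Gamma\}$ in $\End(\R^2)$ contains $xQ$ for all $x\in\R^*$.
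\end{lemma}

\begin{proof} The group $\Gamma$ contains two elements whose axes cross. Their commutator $a$ has trace less than $2$. As $a$ is hyperbolic, $z:=\lambda(a)<-1$. Put $w:=\lambda(b)e^{-\varphi(b)}$, so that $|w|<1$. Since $\varphi(a)=0\neq\varphi(b)$, the four lines $a^\pm,b^\pm$ are distinct.

Let $Q$ be the projection onto $a^+$ along $b^-$, and let $\Sigma=\{x\in\R^*:xQ\in\mathcal{S}\}$. This is a closed subsemigroup of $\R^*$. Define a linear form $f$ on $\End(\R^2)$ by $Q_aYQ_b=f(Y)Q$. For $g\in\ker\varphi$ and $m,n\to\infty$,
$$e^{-\varphi(a^mgb^n)}a^mgb^n=z^mw^n\big(f(g)Q+o(1)\big).$$
By Lemma \ref{kronecker}, $\Sigma$ contains $z^jf(g)$ for all $j\in\Z$ whenever $f(g)\neq0$. Since $f(1)\neq0$, the set $\Sigma$ contains negative numbers, and numbers of modulus greater than $1$ and less than $1$. Applying Lemma \ref{kronecker} again, we see that $\Sigma$ is a group.

The element $u=bab^{-1}\in\ker\varphi$ shares no fixed line with $a$ or $b$. So $f(u^j)=Az^j+Bz^{-j}$, where $A=f(Q_u)$ and $B=f(Q_{u^{-1}})$ are non-zero. For large $j$, the ratios $f(u^{j+1})/f(u^j)$ lie in $\Sigma$, differ from $z$ and tend to $z$. Thus $\Sigma$ is a closed non-discrete subgroup of $\R^*$ containing a negative number, and $\Sigma=\R^*$.
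\end{proof}

For $d\geq3$, let $\psi_\varphi(\gamma)\in\SL_d(\R)$ be the positive scalar multiple of
\begin{equation}\label{twist}
\diag\big(\gamma,e^{(d-2)\varphi(\gamma)},\ldots,e^{2\varphi(\gamma)},e^{\varphi(\gamma)}\big)
\end{equation}
with determinant one. The first block shows that $\psi_\varphi$ is a quasi-isometric embedding.

\begin{proposition}\label{real} For $\Gamma$ and $\varphi$ as in Lemma \ref{line}, the representation $\psi_\varphi$ is not a limit of Anosov representations of $\Gamma$ in $\SL_d(\C)$.
\end{proposition}

\begin{proof} It suffices to apply Theorem \ref{criterion} to $\wedge^k\psi_\varphi$ for $1\leq k\leq d-2$. Let $j=d-1-k$. Lemma \ref{line}, applied to $j\varphi$, gives a projection $Q$ and, for each $x\in\R^*$, a sequence with $e^{-j\varphi(\gamma_n)}\gamma_n\to xQ$. Taking determinants, $\varphi(\gamma_n)\to+\infty$.

The $k$ largest scalar entries of (\ref{twist}) at $\gamma_n$ act on $e_3,\ldots,e_{k+2}$, and the last of them is $e^{j\varphi(\gamma_n)}$. Divide the $k$-th exterior power of (\ref{twist}) by their product. The resulting operators fix $e_3\wedge\cdots\wedge e_{k+2}$. On the plane $\C^2\wedge e_3\wedge\cdots\wedge e_{k+1}$ (which is $\C^2$ if $k=1$) they converge to $xQ$. On every other standard basis vector they converge to $0$. So the limit is $xP_1+P_2$, with $P_1,P_2$ as in Theorem \ref{criterion} and independent of $x$.
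\end{proof}

\begin{corollary}\label{sharp} Let $\Gamma<\SL_2(\R)$ be convex cocompact, $\varphi:\Gamma\to\R$ a homomorphism and $d=3$. Then $\psi_\varphi$ is a limit of Anosov representations in $\SL_3(\C)$ if and only if $|\varphi(\gamma)|\leq\log|\lambda(\gamma)|$ for all $\gamma\neq1$.
\end{corollary}

\begin{proof} Proposition \ref{real} shows that the condition is necessary. By \cite{Bar} and \cite[Thm. 2]{Lah}, $\psi_\varphi$ is Anosov when $\sup_{\gamma\neq1}|\varphi(\gamma)|/\log|\lambda(\gamma)|<1$. So under the stated condition $\psi_{r\varphi}$ is Anosov for $0<r<1$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{stability}] We first find a non-zero $Z\in\mathfrak{a}$ whose centralizer $\mathfrak{l}$ contains a copy of $\mathfrak{so}(3,1)\cong\mathfrak{sl}_2(\C)$. Any proper subset $\Theta$ of the simple restricted roots vanishes on some $Z\neq0$, and then $\mathfrak{l}$ contains the subalgebra $\mathfrak{g}_\Theta$ generated by the root spaces of $\pm\Theta$.

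Suppose that $\mathfrak{g}$ is not split; this includes the complex case. Then some simple root $\alpha$ has multiplicity $m\geq2$ while $2\alpha$ is not a root. Indeed, in a reduced system every root is conjugate to a simple one, and not all multiplicities are $1$. In a system of type $BC_r$, $r\geq2$, the roots $e_i-e_j$ have multiplicity $2$, $4$ or $6$ \cite[Ch. X, Table VI]{Hel}. For $\Theta=\{\alpha\}$ we get $\mathfrak{g}_\Theta\cong\mathfrak{so}(m+1,1)$, which contains $\mathfrak{so}(3,1)$.

Suppose that $\mathfrak{g}$ is split. Its Dynkin diagram is not $A_2$, $A_3$, $B_2$ or $G_2$, so it has a proper subdiagram $\Theta$ of type $B_2$ or $A_3$. Then $\mathfrak{g}_\Theta$ is $\mathfrak{so}(3,2)$ or $\mathfrak{sl}_4(\R)$, and both contain $\mathfrak{so}(3,1)$.

As $\SL_2(\C)$ is simply connected, we obtain a homomorphism $\iota:\SL_2(\C)\to L$ whose adjoint action on $W:=\mathfrak{l}$ is non-trivial. View $\pi_1M$ as a cocompact lattice in $\SL_2(\C)$, and let $\rho_0$ be the restriction of $\iota$. For a suitable inner product, the singular values of $\Ad\rho_0(\gamma)$ on $W$ are fixed powers of $\|\gamma\|$, with exponents that are not all equal. Hence $\rho_0$ is Anosov on $W$. The fibration gives an epimorphism $\pi_1M\to\Z$ whose kernel is a closed surface group. Now Theorem \ref{fibration} applies.
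\end{proof}

\begin{corollary}\label{cubulated} Let $\Gamma$ be a non-elementary hyperbolic group which acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex, and whose first $\ell^2$-Betti number is zero. There is a torsion-free subgroup $\Gamma'$ of finite index such that, for $\K=\R,\C$ and all large $d$, the space $\Hom(\Gamma',\SL_d(\K))$ has a non-empty open subset with properties \textup{(i)--(iii)} of Theorem \ref{stability}.
\end{corollary}

\begin{proof} By \cite{Ago13,Ago08}, $\Gamma$ is virtually special and hence virtually RFRS. By Kielak's theorem \cite{Kie}, a torsion-free subgroup $\Gamma'$ of finite index maps onto $\Z$ with finitely generated kernel. By \cite{DFWZ}, we may also assume that $\Gamma'$ has an Anosov representation in some $\SL_n(\R)$. For $d>n$, add a trivial block and apply Theorem \ref{fibration} with $Z=\diag((d-n)I_n,-nI_{d-n})$ and $W=\K^n$.
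\end{proof}

\begin{proof}[Proof of Theorem \ref{density}] We may assume that $G$ is simply connected. Indeed, $\Gamma$ is finitely presented, so if a representation lifts to the universal cover, then nearby representations have nearby lifts.

\medskip
\noindent {\em Step 1: Defining the representation.} Let $T$ be the maximal torus containing $\exp\mathfrak{a}$. For $g\in T$, define $\log|g|\in\mathfrak{a}$ by $\mu(\log|g|)=\log|\mu(g)|$ for all weights $\mu$. Fix a root $\beta$, with root homomorphism $\iota:\SL_2(\C)\to G$ and coroot $\beta^\vee(z)=\iota(\diag(z,z^{-1}))$. The identity component $S$ of $\ker\beta\subset T$ is a non-trivial torus commuting with the image of $\iota$.

View $\Gamma$ as a convex cocompact subgroup of $\SL_2(\C)$. Choose $a,b\in\Gamma$ which are linearly independent in $H_1(\Gamma,\mathbb{Q})$. They have no common fixed line. Since $S$ is divisible, there is a homomorphism $\chi:\Gamma\to S$ with arbitrarily prescribed values at $a$ and $b$. Set
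$$\rho(\gamma):=\iota(\gamma)\chi(\gamma).$$
On the subalgebra $d\iota(\mathfrak{sl}_2(\C))$, the representation $\Ad\rho$ is the adjoint representation of $\Gamma<\SL_2(\C)$. So $\rho$ is a quasi-isometric embedding.

Put $T_a=\beta^\vee(\lambda(a))\chi(a)$ and $X_a=\log|T_a|$, and define $T_b,X_b$ likewise. As $\chi$ varies, $X_a$ and $X_b$ range independently over the affine hyperplanes $\beta=2\log|\lambda(a)|$ and $\beta=2\log|\lambda(b)|$. They thus span arbitrary rays in the half-space $\beta>0$. We choose $\chi$ such that:

\smallskip
\noindent (a) in each $V_\alpha$, no weight is maximal both at $X_a$ and at $X_b$;

\noindent (b) $X_a$ and $X_b$ are regular, and each point of $[X_a,X_b]$ lies on at most one root hyperplane;

\noindent (c) for every root $\delta\neq\pm\beta$, the group $\langle\delta(T_a),\delta(T_b)\rangle$ is dense in $\C^*$.
\smallskip

To obtain (a), take $Z\neq0$ in $\mathfrak{a}$ with $\beta(Z)=0$, and move $X_a$ far in the direction $Z$ and $X_b$ far in the direction $-Z$. A weight maximal at $X_a$ is then maximal at $Z$, and a weight maximal at $X_b$ is minimal at $Z$. No weight is both, so (a) holds on a non-empty open set of pairs $(\chi(a),\chi(b))$. Condition (b) holds for almost every pair. So does (c), because $\delta:S\to\C^*$ is onto and almost every pair in $\C^*$ generates a dense subgroup.

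\medskip
\noindent {\em Step 2: Crossing a wall.} Fix a simple root $\alpha$. At a regular point, a unique weight of $V_\alpha$ is maximal, and it depends only on the Weyl chamber. By (a), this weight changes at some point $X$ as we move from $X_a$ to $X_b$, say from $\mu_1$ to $\mu_2$. Let $w$ be the Weyl group element taking the positive chamber to the chamber just before $X$. By (b), $w^{-1}X$ lies on exactly one wall of the positive chamber. The reflection in this wall moves $\omega_\alpha$, so the wall is $\ker\alpha$. Hence
$$\mu_1=w\omega_\alpha,\qquad\mu_2=\mu_1-\delta,\qquad\delta:=w\alpha.$$
The weights maximal at $w^{-1}X$ are those of the form $\omega_\alpha-j\alpha$, namely $\omega_\alpha$ and $\omega_\alpha-\alpha$. So $\mu_1$ and $\mu_2$ are the only weights maximal at $X$. Both have multiplicity one; let $P_1,P_2$ be the projections onto their weight lines. Also $\delta(X_a)>0>\delta(X_b)$, and $\delta\neq\pm\beta$ because $\beta(X)>0$.

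\medskip
\noindent {\em Step 3: Applying Theorem \ref{criterion}.} As $m,n\to\infty$, the matrices $\lambda(a)^{-m}\lambda(b)^{-n}a^mb^n$ converge to $Q_aQ_b$. This matrix has rank one and trace $c\neq0$. Therefore $a^mb^n$ is diagonalized by matrices $h_{m,n}$ converging to some $h\in\SL_2(\C)$, and
$$\rho(a^mb^n)=\iota(h_{m,n})\,T_{m,n}\,\iota(h_{m,n})^{-1},\qquad T_{m,n}=\beta^\vee(c+o(1))\,T_a^mT_b^n.$$
Let $x\in\R^*$. By (c) and Lemma \ref{kronecker}, we can let $m,n\to\infty$ so that $\delta(T_{m,n})\to x$. Then $\delta(mX_a+nX_b)$ is bounded, so $(mX_a+nX_b)/(m+n)\to X$. Consequently $\mu(T_{m,n})/\mu_2(T_{m,n})\to0$ for every weight $\mu\neq\mu_1,\mu_2$ of $V_\alpha$, and
$$\mu_2(T_{m,n})^{-1}\,\tau_\alpha\rho(a^mb^n)\longrightarrow\tau_\alpha\iota(h)\,(xP_1+P_2)\,\tau_\alpha\iota(h)^{-1}.$$
The element $h$ does not depend on $x$, and $\dim V_\alpha\geq3$. By Theorem \ref{criterion} and (A2), a neighbourhood of $\rho$ contains no $\alpha$-Anosov representation. Intersecting these neighbourhoods over all $\alpha$ finishes the proof.
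\end{proof}

\begin{proof}[Proof of Theorem \ref{zariski}] (i) Let $\Delta<\SL_2(\R)$ be a convex cocompact free group of rank $n-1$ whose limit set does not contain the line $\R e_1$. No $\gamma\neq1$ fixes this line. The accumulation points of $\gamma/\|\gamma\|$ have rank one, with image and kernel in the limit set. Hence there is $c>0$ with $|\gamma_{21}|\geq c\|\gamma\|$ for all $\gamma\neq1$.

Choose $\varphi:\Delta\to\R$ as in Lemma \ref{line}, and set
$$p=e_1+e_3,\qquad\theta=-e_1^*+ie_2^*+e_3^*,$$
so that $\theta(p)=0$. Let $Y$ be the matrix (\ref{twist}) for $\gamma\neq1$, and let $y=e^{(d-2)\varphi(\gamma)}$. Then $\|Y\|=\max\{\|\gamma\|,y\}$ and
$$\theta(Yp)=(y-\gamma_{11})+i\gamma_{21}.$$
The imaginary part gives $\|\gamma\|\leq c^{-1}|\theta(Yp)|$, and then the real part gives $y\leq(1+c^{-1})|\theta(Yp)|$. As $\psi_\varphi$ is a quasi-isometric embedding, it satisfies (\ref{pp}) for some constant. By Lemmas \ref{pingpong} and \ref{dense}, it extends to a Zariski dense quasi-isometric embedding $\Delta\ast\Z\to\SL_d(\C)$. This is not a limit of Anosov representations, because its restriction to $\Delta$ is not, by Proposition \ref{real}.

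\medskip
(ii) View $\Delta=\pi_1M$ as a lattice in the group $\mathsf{SO}_0(3,1)$ of the form $x_1^2+x_2^2+x_3^2-x_4^2$. Let $\varphi$ be given by the fibration, and apply Theorem \ref{fibration} with $Z=\diag(-I_4,4,0,\ldots,0)$ and $W=\R^4$. Fix a large $s$, so that the conclusion holds for
$$\rho_s(\gamma)=\diag\big(e^{-s\varphi(\gamma)}\gamma,\ e^{4s\varphi(\gamma)},\ I_{d-5}\big).$$
Set $p=e_4+e_5+e_6$ and $\theta=4e_4^*+e_5^*-5e_6^*$. We claim that (\ref{pp}) holds, with a single constant, on a neighbourhood $\mathcal{U}$ of $\rho_s$.

Conjugation by an element close to $1$ changes $\theta(\rho(\gamma)p)$ by a small multiple of $\|\rho(\gamma)\|$. So by Theorem \ref{fibration} (i) we may assume $\rho=\diag(\chi_1A,\chi_2,B)$. Here $\chi_1,\chi_2$ are positive characters, $A:\Delta\to\SL_4(\R)$ is close to the inclusion, and $B$ is close to the trivial representation. We have $\chi_1^4\chi_2\det B=1$. By the arithmetic--geometric mean inequality,
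\begin{equation}\label{mean}
\theta(\rho p)=F-5B_{11},\qquad F:=4\chi_1A_{44}+\chi_2\geq5(\det B)^{-1/5}A_{44}^{4/5}.
\end{equation}
By Lemma \ref{positive}, $A_{44}(\gamma)$ is positive, comparable to $\|A(\gamma)\|$ and exponentially large in $|\gamma|$, uniformly in $\rho$. For any $\varepsilon>0$, shrinking $\mathcal{U}$ ensures $\|B(\gamma)\|\leq e^{\varepsilon|\gamma|}$. For $\varepsilon$ small, (\ref{mean}) shows that $F$ grows exponentially, and that $F\geq10\|B\|$ outside a finite subset of $\Delta$ independent of $\rho$. Outside that subset, $\theta(\rho p)\geq F/2$ and $\|\rho\|$ is uniformly comparable to $F$. For each of the remaining $\gamma\neq1$, we have $\gamma_{44}>1$, so (\ref{mean}) gives $\theta(\rho_s(\gamma)p)\geq5\gamma_{44}^{4/5}-5>0$. The claim follows by continuity.

Take $\mathcal{U}$ open and contained in the set $\Omega$ of Theorem \ref{fibration}, and let $\mathcal{B}$ be given by Lemma \ref{pingpong}. The open set $\mathcal{U}\times\mathcal{B}\subset\Hom(\Delta\ast\Z,\SL_d(\R))$ consists of quasi-isometric embeddings. None is Anosov or locally rigid, as one sees by restricting to $\Delta$. By Lemma \ref{dense}, it has a non-empty open subset of Zariski dense representations.
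\end{proof}

\begin{rmks} (i) In $\SL_3(\C)$, the examples of Theorem \ref{stability} are the small deformations of $\gamma\mapsto\diag(e^{s\varphi(\gamma)}\gamma,e^{-2s\varphi(\gamma)})$ for $s$ large. At $s=0$ this representation is Anosov. So a path of quasi-isometric embeddings joins the Anosov locus to an open set of quasi-isometric embeddings disjoint from it.

\noindent (ii) In the four excluded Lie algebras, no proper Levi subalgebra contains $\mathfrak{sl}_2(\C)$, so our construction does not apply. We make no claim about Question \ref{question} (i) in these cases.
\end{rmks}

\appendix
\section{Two auxiliary lemmas}

The first lemma is a standard stability estimate. We prove it in the form used above.

\begin{lemma}\label{positive} Let $\Delta<\mathsf{SO}_0(3,1)$ be a cocompact lattice. There is $c>0$ such that every representation $A:\Delta\to\SL_4(\R)$ close enough to the inclusion satisfies $A(\gamma)_{44}\geq c\|A(\gamma)\|$ and $A(\gamma)_{44}\geq ce^{c|\gamma|}$ for all $\gamma$.
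\end{lemma}

\begin{proof} For $g\in\mathsf{SO}_0(3,1)$, let $r(g)$ be the hyperbolic distance from $e_4$ to $ge_4$. The Cartan decomposition gives $\|g\|=e^{r(g)}$ and $\|g-e^{r(g)}u_g\otimes\theta_g\|\leq1$. Here $u_g$ is a future null vector of Euclidean norm one, and $\theta_g$ is the Euclidean product with such a vector. In particular $\theta_g(u_h)\geq0$ and $e_4^*(u_g)=\theta_g(e_4)=1/\sqrt2$.

Let the orbit of $e_4$ be $D$-dense in hyperbolic space, put $\eta=e^{-6D}/2$, and let $R$ be large. The finitely many $\gamma$ with $r(\gamma)<R$ are handled by continuity. For any other $\gamma$, cut the geodesic from $e_4$ to $\gamma e_4$ into $k$ pieces with lengths in $[R,2R]$, and choose orbit points within $D$ of the cuts. This gives $\gamma=g_1\cdots g_k$ with $g_i\in\Delta$ and
$$R-2D\leq r(g_i)\leq2R+2D,\qquad r(g_ig_{i+1})\geq r(g_i)+r(g_{i+1})-6D.$$
Write $u_i=u_{g_i}$ and $\theta_i=\theta_{g_i}$. For large $R$, the second inequality gives $\theta_i(u_{i+1})\geq\eta$. The $g_i$ lie in a finite set. So for $R$ large and $A$ close to the inclusion,
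$$A(g_i)=e^{r(g_i)}(u_i\otimes\theta_i+E_i),\qquad\|E_i\|\leq\eta^2/8,\qquad e^{r(g_i)}\eta\geq4.$$

If $\theta_i(w)\geq\frac\eta2\|w\|>0$, then $A(g_i)w=e^{r(g_i)}\theta_i(w)(u_i+e)$ with $\|e\|\leq\eta/4$. For $i>1$ we then have $\theta_{i-1}(u_i+e)\geq\frac{3\eta}4\geq\frac\eta2\|u_i+e\|$. By induction, every $v$ with $\|v-e_4\|\leq\frac1{10}$ satisfies
$$A(\gamma)v=t(u_1+e),\qquad t\geq2^k,\qquad\|e\|\leq\tfrac18.$$
Thus the linear form $\ell(v)=e_4^*(A(\gamma)v)$ satisfies $\ell(v)\geq2^{k-1}$ and $\|A(\gamma)v\|\leq3\ell(v)$ on this ball. Being positive on the ball, $\ell$ is at most $2\ell(e_4)$ there. Hence $\|A(\gamma)\|\leq120\,\ell(e_4)$. Since $\ell(e_4)=A(\gamma)_{44}$ and $k\geq r(\gamma)/2R$, the lemma follows.
\end{proof}

\begin{lemma}\label{dense} Let $g\in\SL_d(\K)$ be non-scalar, and let $\mathcal{B}\subset\SL_d(\K)$ be an open set containing a matrix with $d$ distinct positive eigenvalues. There is $b\in\mathcal{B}$ such that every pair close to $(g,b)$ generates a Zariski dense subgroup.
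\end{lemma}

\begin{proof} Choose $b\in\mathcal{B}$, diagonalizable over $\K$, with $d-1$ multiplicatively independent positive eigenvalues. The Zariski closure of $\langle b\rangle$ is a maximal torus, with Lie algebra $\mathfrak{t}\subset\mathfrak{sl}_d(\C)$. Each entry of $hg^{\pm1}h^{-1}$ is a non-zero regular function of $h$. So after conjugating $b$ slightly, all entries of $g^{\pm1}$ in an eigenbasis of $b$ are non-zero. Then $\Ad(g)\mathfrak{t}$ projects non-trivially to every root space. The Lie algebra of the Zariski closure of $\langle g,b\rangle$ is the sum of $\mathfrak{t}$ and some root spaces, and it contains $\Ad(g)\mathfrak{t}$. It is therefore $\mathfrak{sl}_d(\C)$.

An infinite subgroup is Zariski dense exactly when it acts irreducibly on $\mathfrak{sl}_d(\C)$. Irreducibility is an open condition, and so is having an eigenvalue of modulus greater than one. This gives the conclusion for nearby pairs.
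\end{proof}

\begin{thebibliography}{99}

\bibitem{Ago08} I. Agol, {\em Criteria for virtual fibering}, J. Topol. 1 (2008).

\bibitem{Ago13} I. Agol, {\em The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem{Bar} T. Barbot, {\em Three-dimensional Anosov flag manifolds}, Geom. Topol. 14 (2010).

\bibitem{BBD} J. Bochi, C. Bonatti and L. J. D\'iaz, {\em Robust vanishing of all Lyapunov exponents for iterated function systems}, Math. Z. 276 (2014).

\bibitem{BPS} J. Bochi, R. Potrie and A. Sambarino, {\em Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).

\bibitem{BB} J. Brock and K. Bromberg, {\em On the density of geometrically finite Kleinian groups}, Acta Math. 192 (2004).

\bibitem{BCM} J. Brock, R. Canary and Y. Minsky, {\em The classification of Kleinian surface groups, II: the ending lamination conjecture}, Ann. of Math. 176 (2012).

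\bibitem{BCP} J. Brum, L. Carvajales and R. Potrie, {\em Some deformation invariants of Anosov surface groups in $\SL_3(\R)$}, arXiv:2612.20756.

\bibitem{CLP} L. Carvajales, P. Lessa and R. Potrie, {\em Quasi-isometric free group representations into $\SL_3(\R)$}, arXiv:2411.03509.

\bibitem{Cul} M. Culler, {\em Lifting representations to covering groups}, Adv. Math. 59 (1986).

\bibitem{DGKLM} J. Danciger, F. Gu\'eritaud, F. Kassel, G.-S. Lee and L. Marquis, {\em Convex cocompactness for Coxeter groups}, J. Eur. Math. Soc. 27 (2025).

\bibitem{DFWZ} S. Douba, B. Fl\'echelles, T. Weisman and F. Zhu, {\em Cubulated hyperbolic groups admit Anosov representations}, Geom. Topol. 29 (2025).

\bibitem{GGKW} F. Gu\'eritaud, O. Guichard, F. Kassel and A. Wienhard, {\em Anosov representations and proper actions}, Geom. Topol. 21 (2017).

\bibitem{GW} O. Guichard and A. Wienhard, {\em Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

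\bibitem{Hel} S. Helgason, {\em Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem{KLP} M. Kapovich, B. Leeb and J. Porti, {\em A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol. 22 (2018).

\bibitem{Kas} F. Kassel, {\em Geometric structures and representations of discrete groups}, Proceedings of the ICM, Rio de Janeiro, 2018.

\bibitem{Kie} D. Kielak, {\em Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020).

\bibitem{Lab} F. Labourie, {\em Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem{Lah} M. Lahn, {\em Reducible suspensions of Anosov representations}, arXiv:2312.09886.

\bibitem{NS} H. Namazi and J. Souto, {\em Non-realizability and ending laminations: proof of the density conjecture}, Acta Math. 209 (2012).

\bibitem{Ohs} K. Ohshika, {\em Realising end invariants by limits of minimally parabolic, geometrically finite groups}, Geom. Topol. 15 (2011).

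\bibitem{Pot} R. Potrie, {\em Robust dynamics, invariant structures and topological classification}, Proceedings of the ICM, Rio de Janeiro, 2018.

\bibitem{Sto} D. Stowe, {\em The stationary set of a group action}, Proc. Amer. Math. Soc. 79 (1980).

\bibitem{Sul} D. Sullivan, {\em Quasiconformal homeomorphisms and dynamics II: structural stability implies hyperbolicity for Kleinian groups}, Acta Math. 155 (1985).

\bibitem{Tit} J. Tits, {\em Free subgroups in linear groups}, J. Algebra 20 (1972).

\bibitem{Tso20} K. Tsouvalas, {\em Quasi-isometric embeddings inapproximable by Anosov representations}, arXiv:2002.11782.

\bibitem{Tso24} K. Tsouvalas, {\em Robust quasi-isometric embeddings inapproximable by Anosov representations}, arXiv:2402.09339.

\bibitem{Tso26} K. Tsouvalas, {\em Robust quasi-isometric embeddings of virtually free groups}, arXiv:2603.25098.

\end{thebibliography}

\end{document}
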